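\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{statement}{Statement}[section]
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\DeclareMathOperator\Rig{Rig}
\DeclareMathOperator\rank{rank}

\title{Sparse tensors have low rank: rigidity and multilinear approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\abstract{We prove that every $n\times\cdots\times n$ tensor of order $d\ge3$
with at most $n^{d-\eps}$ nonzero entries has rank $O(n^{d-1-\delta})$,
$\delta=\delta(\eps)>0$, over any field. So, unlike a matrix, a tensor can have
rank close to the maximal one only if it is dense.

It follows that high tensor rank forces matrix rigidity: if an
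$n\times n\times n$ tensor has rank at least $cn^2$, then one of its slices
can't be brought to rank $cn/2$ by fewer than $n^{2-o(1)}$ changes. It also
follows that near the maximal rank the errors of low-rank approximation of a
tensor in $L_1$ and in $L_\infty$ agree up to a factor $n^{\eps}$.

We apply this to the approximation of functions with mixed smoothness by sums of
$m$ products $u^1(x_1)\cdots u^d(x_d)$. For $d\ge3$, large $r$ and all
$1\le p,q\le\infty$,
$$
m^{-\frac{rd}{d-1}}\ll\Theta_m(W^{(r,\ldots,r)}_p,L_q)\ll
m^{-\frac{rd}{d-1}+\frac{C}{\log r}},
$$
and the lower bound is the exact order if $p\ge\min(q,2)$. Thus the dependence
of the exponent on $p$, which is present in the bilinear case, disappears as
$r\to\infty$.}

\section{Introduction}

Whether a matrix is close to a matrix of small rank depends strongly on the
metric; this is the subject of Matrix rigidity. Here we show that for tensors of
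order three and higher this dependence almost vanishes when the rank is near its
maximum. The reason is a general upper bound for the rank of a sparse tensor.

We begin with the formulations and their background. Sections~\ref{sec_sparse}--\ref{sec_smooth}
contain the proofs. Throughout, $\log$ is the binary logarithm and
$[n]:=\{1,\ldots,n\}$.

\paragraph{Sparsity and tensor rank.}

Let $\mathbb F$ be a field. A tensor of order $d$ and size $n$ is an array
$T\colon[n]^d\to\mathbb F$. Its rank is the least number of summands in a
representation $T=\sum_k u^{1,k}\otimes\cdots\otimes u^{d,k}$. A \textit{fiber}
is a set of $n$ positions obtained by fixing all indices but one. A tensor
supported on a fiber has rank at most one. Hence for a tensor with $s$ nonzero
entries
\begin{equation}
    \label{trivial}
    \rank T\le\min(s,n^{d-1}).
\end{equation}
The maximal rank has order $n^{d-1}$, see~\cite{BCS97}.

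For $d=2$ the bound~\eqref{trivial} is attained for every $s$, by a diagonal
matrix. One could expect it to be nearly sharp for $d=3$ as well. Take a random
set of $n^{2.9}$ positions and fill it with generic numbers. Almost every fiber
then has about $n^{0.9}$ nonzero entries, and there is no visible structure
that could save multiplications. Nevertheless the rank of such a tensor is
polynomially smaller than $n^2$.

\begin{theorem}
    \label{th_sparse}
    Let $T$ be a tensor of order $d\ge3$ and size $n$ over any field.
    \begin{itemize}
        \item[(i)] If $\eps\in(0,1]$ and $T$ has at most $n^{d-\eps}$ nonzero
            entries, then
            $$
            \rank T\le C(\eps)\,n^{d-1-\delta},\quad
            \delta=\delta(\eps):=2^{-170/\eps}.
            $$
        \item[(ii)] If $T$ has at most $n^{d-400/\log\log n}$ nonzero entries,
            then $\rank T=o(n^{d-1})$, uniformly in $T$.
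    \end{itemize}
\end{theorem}

In computational terms, any $n$ bilinear forms in $n+n$ variables with
$n^{3-\eps}$ monomials in total can be evaluated with $O(n^{2-\delta})$
non-scalar multiplications. The exponent $d$ in the hypothesis is of course the
best possible. The value of $\delta$ is poor, but for sparser tensors one can
give a reasonable constant. We show that any tensor of order three with $n^2$
nonzero entries, for instance the multiplication table of a quasigroup with
arbitrary weights, has rank $O(n^{1.98})$ (Statement~\ref{stm_latin}).

In the other direction, a generic subcube gives tensors with $s$ nonzero entries
and rank $\gg s^{1-1/d}$. A matching upper bound for $d=3$ and $s=n^{3/2}$ would
imply that the exponent of matrix multiplication equals~$2$.

\paragraph{Rigidity.}

Following Valiant~\cite{V77}, let $\Rig(A,m)$ be the least number of entries in
which a matrix $A$ differs from a matrix of rank at most $m$. Two long-standing
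problems of Complexity theory are to exhibit explicit matrices with
$\Rig(A,cn)\ge n^{1+c}$ and explicit tensors of high rank. Malykhin~\cite{M22}
asked how rigidity is related to $\ell_p$-approximation, and whether explicit
$\ell_1$-rigid matrices can be found.

For matrices these notions are really different. Hadamard and Fourier matrices
are far from low rank in $\ell_2$ and $\ell_\infty$. However, the Walsh--Hadamard
and Fourier matrices are not rigid~\cite{AW17,DL20}, and they are well
approximated in $\ell_p$, $p<2$, see~\cite{M22,S26,M26}. The identity matrix has
full rank and is not rigid at all.

For tensors the picture is different. By Theorem~\ref{th_sparse}, changing
$n^{d-\eps}$ entries changes the rank by $O(n^{d-1-\delta})$, so a tensor of
nearly maximal rank is automatically rigid. Moreover, it must contain rigid
matrices. Denote by $T_z=(T_{x,y,z})_{x,y}$, $z\in[n]$, the slices of a tensor
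of order three.

\begin{theorem}
    \label{th_slices}
    Let $c>0$, $n\ge n_0(c)$, $\theta:=400/\log\log n$, and let $T$ be a tensor
    of order three and size $n$ over any field. If $\rank T\ge cn^2$, then
    $$
    \frac1n\sum_{z=1}^n\Rig(T_z,cn/2)\ge n^{2-\theta}.
    $$
    If $T$ is real and all tensors $\widetilde T$ with
    $\max|T_{x,y,z}-\widetilde T_{x,y,z}|\le1/3$ have rank at least $cn^2$, then
    $$
    \frac1n\sum_{z=1}^n\;\min_{\rank B\le cn/2}\;
    \sum_{x,y}|T_{x,y,z}-B_{x,y}|\ge\frac13n^{2-\theta}.
    $$
\end{theorem}

Thus an explicit tensor of rank $cn^2$ would give a list of $n$ explicit matrices,
one of which has almost the largest possible rigidity, far beyond what Valiant's
circuit lower bound requires. We do not construct such tensors or matrices. Read
in the opposite direction, the argument turns non-rigidity theorems into upper
bounds for tensor rank; see~\eqref{rank_rig} below.

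For a real tensor we use the norm$\|T\|_p:=(n^{-d}\sum_I|T_I|^p)^{1/p}$, with $\|T\|_\infty:=\max_I|T_I|$, and put
$$
\Theta_m(T)_p:=\inf_{\rank\widetilde T\le m}\|T-\widetilde T\|_p.
$$

\begin{theorem}
    \label{th_norms}
    Let $d\ge3$ and $\eps\in(0,1]$. For any real tensor $T$ of order $d$ and size
    $n$ and any $m\ge0$,
    $$
    \Theta_{m+m_0}(T)_\infty\le n^\eps\,\Theta_m(T)_1,\quad
    m_0:=C(\eps)\,n^{d-1-\delta(\eps)}.
    $$
\end{theorem}

For the Walsh--Hadamard matrix of order $n$ the analogous errors in $L_1$ and
$L_\infty$ differ by a fixed power of $n$, see~\cite{M22}. Theorem~\ref{th_norms}
says that no such example exists among tensors.

\paragraph{Multilinear approximation of smooth functions.}

For a function $f$ on $[0,1]^d$ let
$$
\Theta_m(f,L_q):=\inf_{u^{j,k}}\Bigl\|f-\sum_{k=1}^m u^{1,k}(x_1)\cdots
u^{d,k}(x_d)\Bigr\|_{L_q[0,1]^d},
$$
and let $\Theta_m(\mathcal F,L_q)$ be the supremum over $f\in\mathcal F$. We
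consider the usual periodic classes $W^{\mathbf r}_p$, $\mathbf r=(r,\ldots,r)$,
of functions with mixed derivative bounded in $L_p$, see~\cite{DTU18}.

Temlyakov~\cite{T89} obtained the upper bound $m^{-rd/(d-1)}$ for $p=q=2$.
Bazarkhanov and Temlyakov~\cite{BT15} proved upper bounds with extra logarithmic
factors for $2\le q<\infty$. Malykhin~\cite[Theorem~3]{M22} proved that
\begin{equation}
    \label{lower}
    \Theta_m(W^{\mathbf r}_\infty,L_1)\gg m^{-\frac{rd}{d-1}},
\end{equation}
which gave the exact order for $q\le2\le p$.

In the bilinear case $d=2$ the exponent depends on $p$ and $q$, see~\cite{T92}.
For example, the Fej\'er kernels $K_{2m}(x-y)$ and the Eckart--Young theorem show
that
$$
\Theta_m(W^{(r,r)}_1,L_2)\gg m^{-2r+1/2},
$$
while for $p=2$ the order is $m^{-2r}$. The loss of $1/2$ is the same for all $r$;
it comes from the identity matrix. For $d\ge3$ the loss tends to zero as the
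smoothness grows.

\begin{theorem}
    \label{th_mixed}
    Let $d\ge3$ and $1\le p,q\le\infty$.
    \begin{itemize}
        \item[(i)] For $r\ge r_0(d)$ we have
            $$
            m^{-\frac{rd}{d-1}}\ll\Theta_m(W^{\mathbf r}_p,L_q)\ll
            m^{-\frac{rd}{d-1}+\frac{170}{\log r}}.
            $$
        \item[(ii)] If $p\ge q$ and $r>0$, or if $p\ge2$ and $r\ge3d$, then
            $$
            \Theta_m(W^{\mathbf r}_p,L_q)\asymp m^{-\frac{rd}{d-1}}.
            $$
    \end{itemize}
\end{theorem}

Part (ii) uses only classical tools, while part (i) rests on
Theorem~\ref{th_sparse}. We have not found the exact order for fixed $r$ and
$p<\min(q,2)$. For large $r$ it would be $m^{-rd/(d-1)}$ if the following question
had a positive answer.

\begin{question}
    Is there $c>0$ such that $\rank T\ll n^2(s/n^3)^c$ for all tensors of order
    three and size $n$ with $s$ nonzero entries?
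\end{question}

\paragraph{The method.}

We place many nonzero entries of a slice into a single rank-one tensor. This
produces unwanted cross terms. We arrange that the cross terms of \textit{all}
slices lie on one small set of fibers, where they are cancelled at the cost of one
summand per fiber.

Computing several products at once and then removing the cross terms is the idea
of Pan's trilinear aggregating~\cite{P84}. The combinatorial object that confines
the cross terms is a nearly complete graph decomposed into large induced
matchings. Such graphs were constructed by Alon, Moitra and
Sudakov~\cite{AMS13}, and both constructions used below are variants of theirs.
Induced matchings were used in a similar way for sharing a communication
channel~\cite{BLM93,AMS13} and in coded caching~\cite{STD17}. The closest earlier
results on tensors that we know are due to Pudl\'ak, R\"odl and
Sgall~\cite{PRS97}, who obtained unexpected savings for shifts and permutations
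and for a related notion of tensor rank. The step that we add is a hashing
argument, which reduces an arbitrary sparse tensor to one fixed graph of this kind.

\section{Induced matchings and the rank of sparse tensors}
\label{sec_sparse}

Let $\Gamma$ be a finite set, $\Lambda:=|\Gamma|$. A
\textit{$(\kappa,\beta)$-scheme} on $\Gamma$ consists of a set
$E\subset\Gamma\times\Gamma$ of \textit{exceptional} pairs with
$|E|\le\beta\Lambda^2$, and a partition of the other pairs into at most $\kappa$
classes, such that
\begin{equation}
    \label{scheme}
    (u,v)\ne(u',v')\mbox{ lie in one class}\quad\Longrightarrow\quad(u,v')\in E.
\end{equation}
In other words, the classes are induced matchings in the bipartite graph of
non-exceptional pairs.

The next statement is a bipartite form of the geometric construction
in~\cite{AMS13}. We include the short proof.

\begin{statement}
    \label{stm_ams}
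    For any integers $b\ge2$ and $t\ge1$ there is a $(\kappa,\beta)$-scheme with
    $$
    \Lambda=b^t,\qquad\kappa=16^t\Lambda,\qquad\beta=2\exp(-2t/b^4).
    $$
\end{statement}

\begin{proof}
    Let $\Gamma:=[b]^t\subset\R^t$ with the Euclidean norm $|\cdot|$, and let $\mu$
    be the mean of $|u-v|^2$ over $\Gamma\times\Gamma$. Put
    $$
    E:=\{(u,v)\colon \bigl||u-v|^2-\mu\bigr|>t\}.
    $$
    For a random pair, $|u-v|^2$ is a sum of $t$ independent variables with values
    in $[0,b^2]$. Hoeffding's inequality gives $|E|\le\beta\Lambda^2$.

    The number of vectors $w\in\mathbb Z^t$ with $|w|^2\le2t$ is at most
    $$
    e^{t/2}\Bigl(\sum_{k\in\mathbb Z}e^{-k^2/4}\Bigr)^t\le
    \bigl(e^{1/2}(1+2\sqrt\pi)\bigr)^t\le8^t.
    $$
    So we can greedily color $\Gamma$ in $8^t$ colors in such a way that
    $|u-u'|^2>2t$ for distinct points $u,u'$ of one color. We put two
    non-exceptional pairs in one class if they have the same sum $u+v$ and the same
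    color of $u$. There are at most $(2b)^t8^t=\kappa$ classes.

    Let $(u,v)\ne(u',v')$ be in one class. Then $u\ne u'$, so $|u-u'|^2>2t$.
    Put $a:=u-v$ and $a':=u'-v'$. From $u+v=u'+v'$ we get
    $$
    u-v'=\frac{a+a'}2,\qquad u-u'=\frac{a-a'}2.
    $$
    By the parallelogram law,
    $$
    |u-v'|^2=\frac{|a|^2+|a'|^2}2-|u-u'|^2<\mu+t-2t=\mu-t.
    $$
    Hence $(u,v')\in E$.
\end{proof}

Now we pass from schemes to tensors. We will repeatedly use that a tensor
supported on a union of $F$ fibers has rank at most $F$.

\begin{statement}
    \label{stm_main}
    Suppose that there is a $(\kappa,\beta)$-scheme on a set of $\Lambda$ points.
    Then any tensor $T$ of order three and size $n\ge2$ with at most $s$ nonzero
    entries satisfies
    \begin{equation}
        \label{main_bound}
        \rank T\le\frac{12s}\Lambda+1+\lceil3\log n\rceil
        \left(\Bigl(n+\frac{6s}{\Lambda^2}\Bigr)\kappa+\beta n^2\right).
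    \end{equation}
\end{statement}

\begin{proof}
    We denote positions by $(x,y,z)$. The fibers with fixed $(x,z)$ and with fixed
    $(y,z)$ are the rows and the columns of the slice $T_z$.

    Step 1. There are at most $12s/\Lambda$ rows and columns, in all slices
    together, that contain more than $\Lambda/6$ nonzero entries. Replace their
    entries by zeros and call the result $T'$. Then
    $\rank(T-T')\le12s/\Lambda$, and every row and column of $T'$ has at most
    $\Lambda/6$ nonzero entries.

    Split the support of each slice of $T'$ into as few \textit{packets} as
    possible, each of at most $\lfloor\Lambda^2/6\rfloor+1$ positions. The total
    number of packets is
    $$
    P\le n+6s/\Lambda^2.
    $$

    Step 2. Fix two maps $f,g\colon[n]\to\Gamma$. The \textit{label} of a position
    $(x,y,z)$ is the pair $(f(x),g(y))$. A position in the support of $T'$ is
    called \textit{isolated} if no other position of its packet has the same label.
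    Put
    $$
    \mathcal E(f,g):=\{(x,y)\in[n]^2\colon(f(x),g(y))\in E\}.
    $$
    We claim that any tensor $S$ supported on isolated positions satisfies
    \begin{equation}
        \label{isolated}
        \rank S\le P\kappa+|\mathcal E(f,g)|.
    \end{equation}

    Take a packet and a class of the scheme. Let
    $(x_1,y_1,z),\ldots,(x_k,y_k,z)$ be the isolated positions of this packet
    whose labels lie in this class. Consider the tensor of rank at most one
    \begin{equation}
        \label{aggregate}
        \Bigl(\sum_{i=1}^k e_{x_i}\Bigr)\otimes
        \Bigl(\sum_{j=1}^k S_{x_j,y_j,z}\,e_{y_j}\Bigr)\otimes e_z,
    \end{equation}
    where $e_x$ are the coordinate vectors. In its expansion the terms with $i=j$
    reproduce $S$ at our $k$ positions. The labels of these positions are distinct,
    so~\eqref{scheme} shows that $(x_i,y_j)\in\mathcal E(f,g)$ for $i\ne j$.

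    Subtract from $S$ the tensors~\eqref{aggregate} for all packets and all
    classes; there are at most $P\kappa$ of them. What remains consists of the
    terms with $i\ne j$ and of the entries of $S$ with exceptional labels. All of
    them lie on the fibers $\{(x,y)\}\times[n]$ with $(x,y)\in\mathcal E(f,g)$. This
    proves~\eqref{isolated}.

    Step 3. Choose all values of $f$ and $g$ independently and uniformly in
    $\Gamma$. Then $\mathsf E|\mathcal E(f,g)|\le\beta n^2$.

    Fix a position in the support of $T'$. Another position of its packet has the
    same label with probability $1/\Lambda$ if it lies in the same row or column,
    and with probability $1/\Lambda^2$ otherwise. So the probability that our
    position is not isolated is at most
    $$
    2\cdot\frac\Lambda6\cdot\frac1\Lambda+\frac{\Lambda^2}6\cdot\frac1{\Lambda^2}
    =\frac12.
    $$

    Step 4. Take $R:=\lceil3\log n\rceil$ independent pairs $(f_l,g_l)$, and assign
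    each position of the support to the first $l$ for which it is isolated. This
    gives a decomposition $T'=S_1+\ldots+S_R+S_*$, where $S_l$ is supported on
    positions isolated for $(f_l,g_l)$, and $S_*$ on the unassigned positions. The
    expected number of the latter is at most $n^32^{-R}\le1$.
    By~\eqref{isolated} and averaging,
    $$
    \rank T'\le R(P\kappa+\beta n^2)+1.
    $$
    Together with Step 1 this gives~\eqref{main_bound}.
\end{proof}

\begin{statement}
    \label{stm_general}
    Let $d\ge3$, $n\ge2$, $\eps\in(0,1]$ and $b:=\lceil2^{32/\eps}\rceil$. If a
    tensor $T$ of order $d$ and size $n$ has at most $n^{d-\eps}$ nonzero entries,
    then
    $$
    \rank T\le Cb^2n^{d-1-b^{-5}}\log n
    $$
    with an absolute constant $C$.
\end{statement}

\begin{proof}
    First consider a tensor of order three with at most $s:=n^{3-\eps/2}$ nonzero
    entries. Take the scheme from Statement~\ref{stm_ams} with the least $t$ such
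    that $\Lambda=b^t\ge n^{1-\eps/4}$. Then $\Lambda\le bn^{1-\eps/4}$, and
    $$
    s/\Lambda^2\le n,\qquad s/\Lambda\le n^{2-\eps/4}.
    $$
    We have $16^t=\Lambda^{4/\log b}\le(bn)^{\eps/8}$, so
    $\kappa\le b^2n^{1-\eps/8}$. Since $\Lambda\ge n^{1/2}$,
    $$
    \beta=2\Lambda^{-2/(b^4\ln b)}\le2n^{-b^{-5}}.
    $$
    Note also that $\eps/8\ge b^{-5}$. Therefore~\eqref{main_bound} bounds the rank
    by $Cb^2n^{2-b^{-5}}\log n$.

    In the general case, fix the last $d-3$ indices of $T$ in all possible ways.
    We get $n^{d-3}$ tensors of order three, and $\rank T$ does not exceed the sum
    of their ranks. At most $n^{d-3-\eps/2}$ of them have more than $s$ nonzero
    entries; by~\eqref{trivial} these contribute at most $n^{d-1-\eps/2}$. To the
    others we apply the bound just proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_sparse}]
    We have $b\le2^{33/\eps}$, so $b^{-5}\ge2^{-165/\eps}>\delta(\eps)$. This
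    gives (i).

    For (ii) put $\eps:=400/\log\log n$. Then $2^{32/\eps}=(\log n)^{0.08}$, so for
    large $n$ we have $\eps\le1$ and $b\le(\log n)^{0.1}$.
    Statement~\ref{stm_general} gives
    $$
    \rank T\le Cn^{d-1}(\log n)^{1.2}\,2^{-\sqrt{\log n}}=o(n^{d-1}).\qedhere
    $$
\end{proof}

For sparser tensors it is better to use a scheme based on error-correcting codes,
as in the second construction of~\cite{AMS13}.

\begin{statement}
    \label{stm_latin}
    Any tensor of order three and size $n$ with at most $n^2$ nonzero entries has
    rank $O(n^{1.98})$.
\end{statement}

\begin{proof}
    Let $t$ be the least positive multiple of $5$ with $32^t\ge\sqrt n$. Put
    $\Gamma:=[32]^t$, so that $\Lambda\asymp\sqrt n$ and $2^t\ge n^{1/10}$. Let
    $\gamma:=1-h_2(1/5)>0.27$, where $h_2$ is the binary entropy.

    Call a pair $(u,v)$ exceptional if $u$ and $v$ agree in at least $t/5$
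    coordinates. The share of such pairs is at most
    $\binom t{t/5}32^{-t/5}\le2^{-\gamma t}$.

    By the Gilbert--Varshamov bound there is a linear code
    $\mathcal C\subset\mathbb F_2^t$ with minimal distance at least $t/5$ and
    $|\mathcal C|\ge2^{\gamma t}$. Let $w\in\mathcal C$ act on pairs $(u,v)$ by
    interchanging $u_i$ and $v_i$ for all $i$ with $w_i=1$. This action preserves
    the set of coordinates where $u$ and $v$ agree. On non-exceptional pairs it is
    free, because the support of a nonzero codeword can't lie inside that set. We
    take the orbits as classes. If $(u',v')$ is obtained from $(u,v)$ by a codeword
    $w\ne0$, then $v'$ agrees with $u$ on the support of $w$. So~\eqref{scheme}
    holds.

    We have built a scheme with $\kappa=2^{-\gamma t}\Lambda^2\ll n^{0.973}$ and
    $\beta=2^{-\gamma t}\le n^{-0.027}$. Now~\eqref{main_bound} with $s=n^2$ gives
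    $\rank T\ll n^{3/2}+n^{1.973}\log n$.
\end{proof}

\section{Rigidity of slices and comparison of norms}
\label{sec_rigidity}

Let $T$ be a tensor of order three. Write each slice as $T_z=B_z+S_z$, where
$\rank B_z\le m$. The tensor $B$ with slices $B_z$ has rank at most $nm$. So, for the
tensor $S$ with slices $S_z$,
\begin{equation}
    \label{split}
    \rank T\le nm+\rank S.
\end{equation}
We can choose the $B_z$ so that $S$ has exactly $\sum_z\Rig(T_z,m)$ nonzero entries.
Then Theorem~\ref{th_sparse}(i) gives
\begin{equation}
    \label{rank_rig}
    \frac1n\sum_{z=1}^n\Rig(T_z,m)\le n^{2-\eps}\quad\Longrightarrow\quad
    \rank T\le nm+C(\eps)n^{2-\delta(\eps)}.
\end{equation}

For example, let each slice be obtained from the Walsh--Hadamard matrix by
permuting and scaling its rows and columns, in a way that may depend on the slice.
Then~\eqref{rank_rig} and the theorem of Alman and Williams~\cite{AW17} show that
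$\rank T\ll n^{2-c}$ with an absolute $c>0$.

\begin{proof}[Proof of Theorem~\ref{th_slices}]
    Put $m:=cn/2$. If the first inequality fails, then we can choose $S$
    in~\eqref{split} with at most $n^{3-\theta}$ nonzero entries. By
    Theorem~\ref{th_sparse}(ii), $\rank T\le cn^2/2+o(n^2)$. This is impossible for
    large $n$.

    If the second inequality fails, then we can choose the $B_z$ so that
    $\sum|S_{x,y,z}|\le n^{3-\theta}/3$. Let $S'$ be obtained from $S$ by keeping the
    entries of absolute value greater than $1/3$ and replacing the others by zeros.
    It has at most $n^{3-\theta}$ nonzero entries. The tensor
    $\widetilde T:=B+S'$ differs from $T$ by at most $1/3$ in each entry, and
    $\rank\widetilde T\le cn^2/2+o(n^2)$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_norms}]
    Let $\rank\widetilde T\le m$ and $S:=T-\widetilde T$. By Markov's inequality, at
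    most $n^{d-\eps}$ entries of $S$ exceed $n^\eps\|S\|_1$ in absolute value. They
    form a tensor $S'$, and $\rank S'\le m_0$ by Theorem~\ref{th_sparse}(i). We have
    $$
    \|T-(\widetilde T+S')\|_\infty\le n^\eps\|T-\widetilde T\|_1.
    $$
    It remains to take the infimum over $\widetilde T$.
\end{proof}

The next bound has no factor $n^\eps$, but it starts from the Euclidean norm. It
follows from the estimate of Kashin~\cite{K77} and Garnaev--Gluskin~\cite{GG84} for
the widths of the Euclidean ball.

\begin{theoremA}
    For $1\le k\le n$ there is a subspace $Q\subset\R^n$, $\dim Q\le k$, such that
    for every $x\in\R^n$
    $$
    \min_{y\in Q}\max_i|x_i-y_i|\le C\sqrt{\frac{\log(2n/k)}k}\,
    \Bigl(\sum_ix_i^2\Bigr)^{1/2}.
    $$
\end{theoremA}

\begin{statement}
    \label{stm_kashin}
    For any real tensor $T$ of order $d\ge3$ and size $n$ and any integer $M$,
    $0\le M\le n^{d-1}$,
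    $$
    \Theta_M(T)_\infty\ll\lambda^{3/2}\|T\|_2,\quad\mbox{where }
    \lambda:=\frac{n^{d-1}}{M+1}.
    $$
\end{statement}

\begin{proof}
    Let $\|T\|_2=1$, and note that $\lambda\ge1/2$. Among the fibers in the first
    direction take the $\lfloor M/2\rfloor$ fibers with the largest sum of squares and
    reproduce them exactly. In each of the remaining ones the sum of squares is at
    most $2n^d/(M+1)=2n\lambda$.

    Put $k:=\lfloor M/(2n^{d-2})\rfloor$. If $k=0$, then $\lambda\ge n/2$. We
    approximate the remaining fibers by zero, with the error at most
    $\sqrt{2n\lambda}\le2\lambda$.

    If $k\ge1$, then $n/(4\lambda)\le k\le n$. We approximate each remaining fiber
    by a vector of the subspace $Q$ from Theorem~A. The error is
    $\ll\lambda\sqrt{\log(8\lambda)}\ll\lambda^{3/2}$. A tensor whose fibers in the first
    direction all lie in $Q$ is a sum of at most $k$ tensors $q\otimes T'$, with
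    $q\in Q$ and $T'$ of order $d-1$. So its rank is at most $kn^{d-2}\le M/2$.
\end{proof}

\section{Multilinear approximation of functions with mixed smoothness}
\label{sec_smooth}

In this section the implied constants may depend on $d$, $r$, $\eps$ and $\gamma$. Let
$\mathcal T(n_1,\ldots,n_d)$ be the space of real $1$-periodic trigonometric
polynomials of degree at most $n_j$ in the $j$-th variable, and put
$\mathcal T_n:=\mathcal T(n,\ldots,n)$. We need two standard facts, valid for all
$1\le p\le\infty$; see~\cite[Ch.~2, 3]{DTU18}.

The first is the dyadic decomposition built from de la Vall\'ee Poussin kernels.
Any $f\in W^{\mathbf r}_p$ can be written as
\begin{equation}
    \label{blocks}
    f=\sum_{\mathbf s\in\mathbb Z_+^d}f_{\mathbf s},\qquad
    f_{\mathbf s}\in\mathcal T(2^{s_1},\ldots,2^{s_d}),\qquad
    \|f_{\mathbf s}\|_p\ll2^{-r|\mathbf s|},
\end{equation}
where $|\mathbf s|:=s_1+\ldots+s_d$.

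The second is discretization. For $t\in\mathcal T_n$ let $T$ be the tensor of size
$4n$ formed by the values of $t$ on the uniform grid. Then $\|T\|_p\ll\|t\|_p$. The
discrete convolution with the product of de la Vall\'ee Poussin kernels recovers $t$
from $T$. It is bounded in the uniform norm, and it maps rank-one tensors to products
of univariate functions. Hence
\begin{equation}
    \label{discretization}
    \Theta_M(t,L_\infty)\ll\Theta_M(T)_\infty,\qquad\|T\|_p\ll\|t\|_p.
\end{equation}

\begin{statement}
    \label{stm_reduction}
    Let $\eps,\gamma\ge0$ and $1\le p,q\le\infty$. Suppose that for all $n\ge1$, all
    integers $M$ with $0\le M\le n^{d-1}$, and all $t\in\mathcal T_n$,
    \begin{equation}
        \label{hypothesis}
        \Theta_M(t,L_q)\ll n^\eps\Bigl(\frac{n^{d-1}}{M+1}\Bigr)^\gamma\|t\|_p.
    \end{equation}
    Then for $r>(2d-1)\gamma+2\eps$ we have
    $\Theta_m(W^{\mathbf r}_p,L_q)\ll m^{-\frac{rd-\eps}{d-1}}$.
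\end{statement}

\begin{proof}
    Fix an integer $k\ge0$. We will approximate $f\in W^{\mathbf r}_p$ by
    $\ll2^{(d-1)k}$ products with an error $\ll2^{-(rd-\eps)k}$. For
    $\mathbf s\in\mathbb Z_+^d$ put
    $$
    a:=|\mathbf s|-dk,\qquad\mu:=\max_js_j-k,\qquad D:=\sum_{j=1}^d|s_j-k|.
    $$
    The block $f_{\mathbf s}$ from~\eqref{blocks} will get $\ll N_{\mathbf s}$
    products, where
    $$
    N_{\mathbf s}:=2^{(d-1)k-D/(4d)},\qquad\sum_{\mathbf s}N_{\mathbf s}\ll2^{(d-1)k}.
    $$

    Expand $f_{\mathbf s}$ in the trigonometric system in all variables except one
    with the largest $s_j$. We see that $f_{\mathbf s}$ is a sum of
    $\ll2^{|\mathbf s|-\max s_j}=2^{(d-1)k+a-\mu}$ products. So the blocks with
    \begin{equation}
        \label{cheap}
        a-\mu\le-D/(4d)
    \end{equation}
    can be represented exactly.

    Consider a block for which~\eqref{cheap} fails. If $\mu\le0$, then $D=-a$ and
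    $a\le d\mu$, so $a-\mu\le(1-1/d)a\le-D/(4d)$. Hence $\mu>0$. Then
    $$
    D=2\sum_j\max(s_j-k,0)-a\le2d\mu-a,
    $$
    and the failure of~\eqref{cheap} gives $a>\mu/2+a/(4d)$. It follows that
    $$
    a>0,\qquad\mu\le2a,\qquad D\le4da.
    $$
    In particular, there are $\ll a^d$ such blocks with a given value of $a$.

    We apply~\eqref{hypothesis} with $n:=2^{k+\mu}\le2^{k+2a}$ and
    $M:=\lfloor N_{\mathbf s}\rfloor$. We have
    $$
    \frac{n^{d-1}}{M+1}\le2^{(d-1)\mu+D/(4d)}\le2^{(2d-1)a}.
    $$
    So the total error is
    $$
    \ll\sum_{a\ge1}a^d\,2^{\eps(k+2a)}\,2^{(2d-1)\gamma a}\,2^{-r(dk+a)}
    \ll2^{-(rd-\eps)k}.\qedhere
    $$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_mixed}]
    The lower bounds follow from~\eqref{lower}, because
    $W^{\mathbf r}_\infty\subset W^{\mathbf r}_p$ and $\|\cdot\|_q\ge\|\cdot\|_1$.

    Let us prove the upper bounds in (ii). If $p\ge q$, then~\eqref{hypothesis} holds
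    with $\eps=\gamma=0$; it suffices to approximate $t$ by zero. If $p\ge2$, then
    Statement~\ref{stm_kashin} and~\eqref{discretization} give~\eqref{hypothesis} with
    $\eps=0$ and $\gamma=3/2$. In both cases Statement~\ref{stm_reduction} applies.

    In (i) it is enough to consider $p=1$, $q=\infty$. Let $\eps\in(0,1]$ and
    $\delta=\delta(\eps)$. We check~\eqref{hypothesis} with $\gamma:=d/\delta$. Let $T$
    be the tensor from~\eqref{discretization}. If $M\ge C(\eps)(4n)^{d-1-\delta}$, then
    Theorem~\ref{th_norms} with $m=0$ gives
    $$
    \Theta_M(T)_\infty\le(4n)^\eps\|T\|_1.
    $$
    Otherwise $n^{d-1}/(M+1)\gg n^\delta$, and
    $$
    \Theta_M(T)_\infty\le\|T\|_\infty\le(4n)^d\|T\|_1\ll
    \Bigl(\frac{n^{d-1}}{M+1}\Bigr)^\gamma\|T\|_1.
    $$
    So~\eqref{hypothesis} holds.

    Now take $\eps:=340/\log r$. Then $1/\delta=\sqrt r$. For $r\ge r_0(d)$ we have
    $\eps\le1$ and $r>(2d-1)d\sqrt r+2$. Statement~\ref{stm_reduction} gives the
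    required bound, since $\eps/(d-1)\le170/\log r$.
\end{proof}

\end{document}
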